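\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\Nn}{\mathcal N}
\renewcommand{\P}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\sH}{\mathscr H}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\Rp}{\mathbb R_+^*}
\newcommand{\rL}{\mathrm L}
\newcommand{\ot}{\mathbin{\overline\otimes}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
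\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Wreath-like products and the fundamental groups of group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the fundamental groups of group II$_1$ factors. They are exactly the Polishable subgroups of $\Rp$, and each of them is realized by a finitely generated group. In particular, all countable subgroups occur, whereas the values computed until now were only $\{1\}$ and $\Rp$. Automorphisms are controlled by means of a property (T) wreath-like product whose von Neumann algebra has no outer endomorphisms. We also construct a II$_1$ factor with trivial fundamental group all of whose amplifications are group factors.
\end{abstract}

\section{Introduction}

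The \emph{fundamental group} of a II$_1$ factor $\M$ is the subgroup $\F(\M)=\{t>0\mid \M^t\cong\M\}$ of $\Rp$. Murray and von Neumann defined it in \cite{MvN43}, the paper in which they also showed that a countable ICC group $G$ gives rise to a II$_1$ factor $\rL(G)$. The question that we answer here is which values this invariant takes on the factors $\rL(G)$.

Two values are well documented. One has $\F(\rL(G))=\Rp$ when $\rL(G)$ is hyperfinite \cite{MvN43} and when $G=\mathbb F_\infty$ \cite{Vo90,Ra92}; the same has been announced for all nonabelian free groups \cite{OAI26a}. Connes proved that $\F(\rL(G))$ is countable if $G$ has property (T) \cite{Co80}, and Popa proved that it is trivial for $G=\ZZ^2\rtimes\mathrm{SL}_2(\ZZ)$ \cite{Po01}. Triviality is now known for many groups, including several families with property (T) \cite{CDHK20,CIOS21,CIOS24,OAI26b}. To our knowledge, no group factor has been shown to have any other fundamental group. It was not known, for instance, whether $\F(\rL(G))$ can be $2^{\ZZ}$ or $\mathbb Q_+^*$.

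Outside the class of group factors there are many examples. Popa realized every countable subgroup of $\Rp$ \cite{Po03}, and other constructions appear in \cite{IPP05,Ho07}. Popa and Vaes realized uncountable groups of every Hausdorff dimension in $(0,1)$ \cite{PV08a}; see also \cite{PV08b,De10,Is16}. Very recently, Suzuki found \emph{twisted} group factors with property (T) and nontrivial fundamental group \cite{Su26}. In these works the scaling constants are fed in through a nontracial state, a family of amplifications, an action on a measure space, or a $2$-cocycle. A group factor offers no such external parameter.

We show that, in spite of this, group factors realize everything that can be realized. The statement uses the following standard notion.

\begin{defn}
A subgroup $S\leq\Rp$ is \emph{Polishable} if it carries a Polish group topology for which the inclusion $S\to\Rp$ is continuous.
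\end{defn}

Countable subgroups are Polishable. So is $\F(\M)$ for every separable II$_1$ factor $\M$, because it is the image of the Polish group $\Aut(\M\ot\mathbb B(\ell^2))$ under a continuous homomorphism \cite{PV08a}.

\begin{thm}\label{main}
For a subgroup $S\leq\Rp$, the following are equivalent.
\begin{enumerate}
\item[(a)] $S$ is Polishable.
\item[(b)] $S=\F(\rL(G))$ for some countable ICC group $G$.
\item[(c)] $S=\F(\rL(G))$ for some finitely generated ICC group $G$.
\end{enumerate}
\end{thm}

\begin{cor}
Every countable subgroup of $\Rp$, and the fundamental group of every separable II$_1$ factor, has the form $\F(\rL(G))$ with $G$ finitely generated and ICC. In particular, for such $G$ the group $\F(\rL(G))$ can have any Hausdorff dimension in $[0,1]$.
\end{cor}

The first difficulty is to store an arbitrary real number in a group so that amplification rescales it. The next result does this.

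\begin{thm}\label{ampl}
There are countable ICC groups $\Gamma_t$, $t>0$, such that $\F(\rL(\Gamma_1))=\{1\}$ and $\rL(\Gamma_t)\cong\rL(\Gamma_1)^t$ for every $t>0$.
\end{thm}

Theorem \ref{ampl} is proved in Section \ref{sec:free}. It allows us to carry out the free product construction of Ioana, Peterson and Popa \cite{IPP05} with groups. This realizes every countable $S$, though by infinitely generated groups.

To go further we use the embedding rigidity discovered by Chifan, Ioana, Osin and Sun \cite{CIOS24}. They built a property (T) wreath-like product $C$ such that $\rL(C)$ embeds into $\rL(C)^t$ only for integers $t$, and every endomorphism of $\rL(C)$ is inner. In Section \ref{sec:mark} we amalgamate $C$ with a given group $K$ so that prescribed subgroups $K_j\leq K$ become centralizers of subgroups of $C$. An automorphism of the associated II$_\infty$ factor yields an embedding of $\rL(C)$ into one of its amplifications. We deduce that it fixes $\rL(C)$ pointwise up to an inner automorphism, and hence preserves the algebras of all the $K_j$ \emph{simultaneously}. The use of rigid subalgebras to locate the pieces of an amalgam goes back to \cite{IPP05}.

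Each subgroup $K_j$ can therefore be used to impose one condition on an automorphism. In Section \ref{sec:ext} we design subgroups that impose linear conditions and square summability on a sequence of scaling constants. We also show there how to pass to a finitely generated group without losing any automorphism of the von Neumann algebra. In Section \ref{sec:comp} we describe an arbitrary Polishable group by conditions of these two kinds.

Our construction gives new information even when $S=\Rp$. Answering a question of Connes, Takesaki and Shlyakhtenko, Popa and Vaes \cite{PV08b} found group measure space factors $\M$ with $\F(\M)=\Rp$ for which $\M\ot\mathbb B(\ell^2)$ has no continuous trace scaling action of $\Rp$. We obtain a group factor with this property, and continuity plays no role.

\begin{cor}\label{noflow}
There is a finitely generated ICC group $G$ such that $\F(\rL(G))=\Rp$, but every action of $\Rp$ on $\rL(G)\ot\mathbb B(\ell^2)$, continuous or not, preserves the trace.
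\end{cor}

Our groups split as amalgamated free products. We do not settle whether $\F(\rL(G))$ is trivial for every ICC group $G$ with property (T), as conjectured in \cite{Po06}.

\section{Preliminaries}

\subsection{Traces and amplifications}

Groups written $G,K,\Gamma,\dots$ are countable, von Neumann algebras have separable predual, and homomorphisms between them are normal. The canonical unitaries of $\rL(G)$ are denoted by $u_g$. For a tracial algebra $(\M,\tau)$ we put $\M^\infty=\M\ot\mathbb B(\ell^2)$ and write $\Tr$ for its trace $\tau\otimes\Tr$. We identify $\M$ with $\M\otimes1$ and let $e=1\otimes e_{00}$.

An isomorphism $\alpha$ between algebras with specified traces has \emph{modulus} $t$ if $\Tr\circ\alpha=t\Tr$. For II$_1$ factors, $\M\cong\Nn^t$ if and only if there is an isomorphism $\M^\infty\to\Nn^\infty$ of modulus $t$. An automorphism \emph{preserves} a subalgebra if it maps it onto itself.

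\begin{lem}\label{glue}
Let $G$ be the free product of countably many groups $G_i$ amalgamated over $G_0$. Suppose that $\alpha_i\in\Aut(\rL(G_i)^\infty)$ have modulus $t$, preserve $\rL(G_0)^\infty$ and agree on it. Then they have a common extension of modulus $t$ in $\Aut(\rL(G)^\infty)$. The same holds for trace preserving automorphisms of the algebras $\rL(G_i)$.
\end{lem}

\begin{proof}
The algebra $\rL(G)^\infty$ is the amalgamated free product of the $\rL(G_i)^\infty$ with respect to the trace preserving expectations onto $\rL(G_0)^\infty$. Each $\alpha_i$ commutes with the corresponding expectation.
\end{proof}

Compatible automorphisms of modulus $t$ likewise extend to increasing unions of groups. So the lemma can be iterated with varying amalgamated subgroups.

\subsection{Intertwining and property (T)}

A nonzero $*$-homomorphism $\varphi\colon\Q\to\M^\infty$ is called \emph{finite} if $\Tr(\varphi(1))<\infty$. An \emph{intertwiner} of two finite homomorphisms $\varphi,\psi$ is an element $x\in\varphi(1)\M^\infty\psi(1)$ with $\varphi(a)x=x\psi(a)$ for all $a\in\Q$.

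Let $\Q\subset p\M^\infty p$ with $\Tr(p)<\infty$, and let $\Nn\subset\M$. Following Popa \cite{Po03}, we write $\Q\prec_\M\Nn$ if there are a finite homomorphism $\varphi\colon\Q\to\Nn^\infty$ and a nonzero partial isometry $v\in p\M^\infty\varphi(1)$ such that $av=v\varphi(a)$ for all $a\in\Q$. Relative property (T) is understood as in \cite{Po01}. It holds for every inclusion of a property (T) II$_1$ factor. The next two facts come from \cite[Theorems 1.1, 4.3 and 5.1, and Section 6]{IPP05}.

\begin{thm}[\cite{IPP05}]\label{IPP}
Let $G$ be the free product of countably many groups $G_i$ amalgamated over $G_0$, and let $\M=\rL(G)$.
\begin{enumerate}
\item[(a)] If $\Tr(p)<\infty$ and $\Q\subset p\M^\infty p$ has the relative property (T), then $\Q\prec_\M\rL(G_i)$ for some $i$.
\item[(b)] Let $\varphi,\psi\colon\Q\to\rL(G_i)^\infty$ be finite homomorphisms with $\varphi(\Q)\nprec_{\rL(G_i)}\rL(G_0)$. Then every intertwiner of $\varphi$ and $\psi$ in $\M^\infty$ belongs to $\rL(G_i)^\infty$.
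\end{enumerate}
\end{thm}

\begin{defn}
Let $\sH$ be the smallest class of groups that contains the trivial group and is closed under the following operations:
\begin{enumerate}
\item[(1)] passing from $N$ to $K$, when $N\lhd K$ and $K/N$ has the Haagerup property;
\item[(2)] amalgamated free products of two groups;
\item[(3)] unions of increasing sequences.
\end{enumerate}
\end{defn}

For fixed $K\in\sH$, the class of groups $K'$ with $K\times K'\in\sH$ contains the trivial group and is closed under (1)--(3). Hence $\sH$ is closed under direct products, and so under countable direct sums.

\begin{lem}\label{noT}
Let $\T$ be a II$_1$ factor with property (T).
\begin{enumerate}
\item[(a)] If $N\lhd K$, $K/N$ has the Haagerup property and $\varphi\colon\T\to\rL(K)^\infty$ is a finite homomorphism, then $\varphi(\T)\prec_{\rL(K)}\rL(N)$.
\item[(b)] If $K\in\sH$, there is no finite homomorphism $\T\to\rL(K)^\infty$.
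\end{enumerate}
\end{lem}

\begin{proof}
(a) We use the argument of \cite{CJ85,Po01}. Take positive definite functions in $c_0(K/N)$ that tend to $1$ pointwise. By property (T), the associated multipliers of $\rL(K)^\infty$ tend to the identity in $\|\cdot\|_2$, uniformly on the unitaries of $\varphi(\T)$. So a fixed finite union of cosets of $N$ carries at least half of the $2$-norm of each such unitary. Popa's criterion \cite[Corollary 2.3]{Po03} gives the assertion.

(b) The statement holds for the trivial group. If $\varphi(\T)\prec\rL(K')$, then $\T$ has a finite homomorphism into $\rL(K')^\infty$. Thus the statement is stable under (1) by part (a), and under (2) by Theorem \ref{IPP}(a). For an increasing union $\bigcup K_n$, repeat the proof of (a) with the expectations onto $\rL(K_n)^\infty$ in place of the multipliers.
\end{proof}

\subsection{Three auxiliary groups}

Throughout the paper, $\Alt$ is the group of finitely supported even permutations of $\NN$, and
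$$U=\Alt*\Alt*\cdots,\qquad H=\ZZ^2\rtimes\mathrm{SL}_2(\ZZ).$$
The groups $\Alt$ and $U$ are ICC, perfect and generated by involutions, and they have the Haagerup property. The factor $\rL(\Alt)$ is hyperfinite, and $\rL(U)\cong\rL(\mathbb F_\infty)$ by \cite{Dy93}. In particular, $\rL(U)$ does not have property Gamma and $\F(\rL(U))=\Rp$ \cite{Ra92}. The group $H$ lies in $\sH$ and is generated by torsion elements. The pair $(H,\ZZ^2)$ has the relative property (T), so $\rL(H)$ does not have the Haagerup property.

\begin{thm}\label{known}
\begin{enumerate}
\item[(a)] \emph{(\cite{Po01})} $\F(\rL(H))=\{1\}$.
\item[(b)] \emph{(\cite[Theorem A]{Is16})} If $\M$ is a free product of two diffuse tracial algebras and $\Nn$ is a II$_1$ factor, then $\F(\M\ot\Nn)=\F(\M)\F(\Nn)$.
\item[(c)] \emph{(\cite[Theorem 5.1]{Po06})} Suppose that $\M_1\ot\mathcal R_1=\M_2\ot\mathcal R_2$, where the $\M_i$ are II$_1$ factors without property Gamma and the $\mathcal R_i$ are hyperfinite II$_1$ factors. Then $u\M_1u^*=\M_2^t$ and $u\mathcal R_1u^*=\mathcal R_2^{1/t}$ for some $t>0$ and some unitary $u$.
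\end{enumerate}
\end{thm}

\section{Amplifications of free product group factors}\label{sec:free}

In this section we prove Theorem \ref{ampl} and realize the countable subgroups of $\Rp$. Given a countable family $(\A_i)_{i\in I}$ of subalgebras of a tracial algebra $\M$, we consider the block diagonal inclusion
\begin{equation}\label{block}
\A=\bigoplus_{i\in I}\A_i^\infty\ \subset\ \widetilde\M=\M\ot\mathbb B(\ell^2(I\times\NN)).
\end{equation}
The trace of $\widetilde\M$ restricts to the sum of the traces of the $\A_i^\infty$.

The first proposition says that a free product with $\rL(\mathbb F_\infty)$ depends only on $(\A,\Tr)$, and not on the way $\A$ is cut into summands. It builds on Shlyakhtenko's operator valued semicircular systems \cite{Sh98,Sh99}. Related amplification formulas can be found in \cite{DR00,BDIP23}.

\begin{prop}\label{merge}
Let $\M=(*_{i\in I}\A_i)*\rL(\mathbb F_\infty)$ and $\Nn=(*_{j\in J}\B_j)*\rL(\mathbb F_\infty)$ be tracial free products. Define $\A\subset\widetilde\M$ and $\B\subset\widetilde\Nn$ by \eqref{block}. Then every isomorphism $\psi\colon\A\to\B$ of modulus $t$ extends to an isomorphism $\widetilde\M\to\widetilde\Nn$ of modulus $t$.
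\end{prop}

\begin{proof}
Let $\A$ act on $\mathcal K=\bigoplus_{n\geq1}\rL^2(\A)^{\otimes n}$ by left multiplication on the first leg. For a projection $q\in\A$ of finite trace, define $\ell_q\xi=q\otimes q\xi$ and $s_q=\ell_q+\ell_q^*$. Let $\Phi(\A)$ be the von Neumann algebra generated by $\A$ and all the $s_q$. The tensor powers of the unitary $t^{-1/2}\psi\colon\rL^2(\A)\to\rL^2(\B)$ conjugate $a$ to $\psi(a)$ and $s_q$ to $t^{-1/2}s_{\psi(q)}$. So $\psi$ extends to an isomorphism $\Phi(\A)\to\Phi(\B)$. It remains to find an isomorphism $\Phi(\A)\to\widetilde\M$ that is the identity on $\A$. The modulus of the resulting extension can then be read off on $\A$, since $\widetilde\M$ is a factor.

We record three properties of $\Phi(\A)$. First, $q's_qq'=s_{q'}$ for $q'\leq q$, and $qs_{f_n}q\to s_q$ weakly if $f_n\uparrow1$. So $\A$ and the $s_{f_n}$ generate $\Phi(\A)$.

Second, put $r_q\xi=\xi q\otimes q$. A direct computation shows that $\Phi(\A)$ commutes with the operators $r_q+r_q^*$ and with right multiplication by $\A$ on the last leg. The subspace $\rL^2(\A)$ is cyclic for these operators. If $x\in q\Phi(\A)q$ kills the vector $q$, then it kills $\rL^2(\A)$, and so $x=0$. Thus the vector state defined by $q$ is faithful on $q\Phi(\A)q$.

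Third, $\ell_q^*a\ell_q=\Tr(a)q$ for $a\in q\A q$. Hence, in that state, $s_q$ is a $q\A q$-valued semicircular element with scalar covariance. Equivalently, it is a semicircular element of variance $\Tr(q)$ that is free from $q\A q$ \cite{Sh99}.

We now compare $\Phi(\A)$ with a matrix model. Let $\Omega=I\times\NN$. Adjoin freely to $*_i\A_i$ a free family consisting of standard semicircular elements $x_{\omega\omega}$ and standard circular elements $x_{\omega\omega'}=x_{\omega'\omega}^*$, one for each unordered pair of distinct points of $\Omega$. Let $\X$ be generated by the block diagonal algebra $\A$ and the elements $x_{\omega\omega'}\otimes e_{\omega\omega'}$. For finite $\Omega_0\subset\Omega$, put
$$f=\sum_{\omega\in\Omega_0}1\otimes e_{\omega\omega},\qquad X_f=\sum_{\omega,\omega'\in\Omega_0}x_{\omega\omega'}\otimes e_{\omega\omega'}.$$
Then $X_f$ is semicircular of variance $|\Omega_0|=\Tr(f)$ and free from $f\A f$ \cite{Vo90}. So $(f\A f,s_f)$ and $(f\A f,X_f)$ have the same joint distribution, compatibly as $f$ increases. By faithfulness, $s_f\mapsto X_f$ defines an isomorphism $\Phi(\A)\to\X$ that is the identity on $\A$.

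Finally, fix $i_0\in I$. For $i\neq i_0$, let $x_{(i_0,0),(i,0)}=v_ih_i$ be the polar decomposition, and put $v_{i_0}=1$. Then $v_i$ is a Haar unitary free from $h_i$, and $h_i$ has diffuse distribution \cite{Vo90}. Conjugate $\X$ by the diagonal unitary $\sum_{i,n}v_i\otimes e_{(i,n),(i,n)}$. The result contains $v_ih_iv_i^*\otimes e_{(i_0,0),(i,0)}$, hence its polar part, and hence all matrix units. It therefore equals $\M_0\ot\mathbb B(\ell^2\Omega)$, where $\M_0$ is generated by
$$v_i\A_iv_i^*,\qquad v_ih_iv_i^*,\qquad v_ix_{(i,m),(j,n)}v_j^*\ \text{ for all the remaining pairs.}$$
Conjugating one member of a free family by a unitary generated by the other members does not change the joint distribution. Neither does multiplying a circular member on both sides by such unitaries. So the displayed family is free, and $\M_0\cong\M$ by an isomorphism that sends $v_iav_i^*$ to $a$ for $a\in\A_i$. Composing these maps gives the required isomorphism.
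\end{proof}

In the other direction we need a version of the Kurosh type theorem of \cite{IPP05} in which the free factors may have a center.

\begin{prop}\label{kurosh}
Let $\Gamma=\Gamma'*\big(*_{i\in I}(H\times\Lambda_i)\big)$, where $\Gamma'$ is an infinite group with the Haagerup property, $I\neq\emptyset$, and the $\Lambda_i$ are arbitrary. If $t\in\F(\rL(\Gamma))$, then $\A=\bigoplus_{i\in I}\rL(H\times\Lambda_i)^\infty$ has an automorphism of modulus $t$.
\end{prop}

\begin{proof}
Let $\M=\rL(\Gamma)$ and $\A_i=\rL(H\times\Lambda_i)$, and consider $\A\subset\widetilde\M$. We first note:
\begin{enumerate}
\item[$(*)$] if $\Q$ is diffuse and $\varphi,\psi\colon\Q\to\A$ are finite homomorphisms, then every intertwiner $x\in\widetilde\M$ of $\varphi$ and $\psi$ lies in $\A$.
\end{enumerate}
Indeed, by normal forms in $\Gamma$, the $\A$-bimodule $\rL^2(\widetilde\M)\ominus\rL^2(\A)$ is contained in a multiple of the coarse bimodule. Let $y=x-E_\A(x)$, and let $a_n\in\Q$ be unitaries tending weakly to $0$. Then $\|y\|_2^2=\langle\varphi(a_n)y\psi(a_n)^*,y\rangle\to0$. The same argument applies to $\rL(\Gamma')^\infty\subset\M^\infty$.

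Fix $\alpha\in\Aut(\widetilde\M)$ of modulus $t$, and put $\B=\alpha(\A)$. Then $(*)$ also holds for $\B$.

\begin{claim}\label{coiso}
There is $u\in\widetilde\M$ with $uu^*=1$ and $u^*\B u\subset\A$.
\end{claim}

\begin{proof}[Proof of Claim \ref{coiso}]
Call a partial isometry $v$ \emph{good} if $vv^*\in\B$ and $v^*\B v\subset\A$. View $\A_i$ as the corner $\A_i\otimes e_{00}$ of $\A$, and let $z$ be a nonzero central projection of $\A_i$. We show that there is a good $v$ with $0\neq vv^*\leq\alpha(z)$.

The diffuse algebra $\Q=\alpha(\rL(\ZZ^2)z)$ has the relative property (T) in $\alpha(z)\widetilde\M\alpha(z)$. By Theorem \ref{IPP}(a), there are a finite homomorphism $\varphi\colon\Q\to\mathcal D$ and a nonzero partial isometry $v\in\alpha(z)\widetilde\M\varphi(1)$ with $av=v\varphi(a)$. Here $\mathcal D$ is either $\A$ or $\rL(\Gamma')\ot\mathbb B(\ell^2(I\times\NN))$. As $vv^*$ commutes with $\Q$, it belongs to $\B$ by $(*)$. For $g\in H\times\Lambda_i$, the element $n=\alpha(u_gz)$ normalizes $\Q$. So $v^*nv$ intertwines $\varphi\circ\Ad(n)$ and $\varphi$, and it lies in $\mathcal D$. Thus $v^*\B v\subset\mathcal D$.

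Every nonzero corner of $\A_i$ contains a possibly nonunital copy of an amplification of $\rL(H)$, so it does not have the Haagerup property. This excludes the second possibility for $\mathcal D$. Hence $v$ is good.

Take a maximal family of nonzero good $v_n$ such that the projections $v_nv_n^*$ have orthogonal central supports in $\B$. By the above, these central supports sum to $1$. Let $b_n\in\A$ be isometries with orthogonal ranges. Then $v=\sum_nv_nb_n^*$ is good and $vv^*$ has central support $1$. Choose partial isometries $a_n\in\B$ with $\sum_na_na_n^*=1$ and $a_n^*a_n\leq vv^*$. The element $u=\sum_na_nvb_n^*$ has the required properties.
\end{proof}

Applying the claim to $\alpha^{-1}$, we also get $w$ with $ww^*=1$ and $w^*\A w\subset\B$. Then $y=uw$ satisfies $yy^*=1$ and $y^*\B y\subset\B$. For a nonzero projection $f\in\B$ of finite trace, $fy$ intertwines the identity map of $f\B f$ and $a\mapsto y^*ay$. By $(*)$, $y\in\B$. Symmetrically, $wu\in\A$.

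It follows that $u\A u^*=y(w^*\A w)y^*\subset\B$. Hence $u^*\B u=q\A q$, where $q=u^*u\in\A$. The coisometry $wu\in\A$ has right support below $q$, so $q$ is equivalent to $1$ in $\A$. Take $c\in\A$ with $cc^*=q$ and $c^*c=1$. Then $uc$ is unitary, and $\Ad((uc)^*)\circ\alpha$ restricts to an automorphism of $\A$ of modulus $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ampl}]
Let $E$ be the infinite dihedral group. Since $E=\ZZ\rtimes\{\pm1\}$ and $\{\pm1\}$ acts essentially freely on $\mathbb T$, we have $\rL(E^m)\cong\mathbb M_{2^m}(\mathbb C)\otimes\rL^\infty[0,1]$ for $m\geq1$. A minimal projection of $\mathbb M_{2^m}(\mathbb C)$ has trace $2^{-m}$. So there is a trace preserving isomorphism
$$\rL(H\times E^m)^\infty\cong\rL(H)^\infty\ot\rL^\infty[0,2^{-m}],$$
where intervals carry the unnormalized Lebesgue measure. Given $t>0$, choose integers $m_n\geq1$ with $\sum_n2^{-m_n}=1/t$, and define
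$$\Gamma_t=U*\big(*_n(H\times E^{m_n})\big).$$
The direct sum of the algebras $\rL(H\times E^{m_n})^\infty$ is $\A_t=\rL(H)^\infty\ot\rL^\infty[0,1/t]$. Dilation of the interval gives an isomorphism $\A_t\to\A_1$ of modulus $t$. By Proposition \ref{merge}, $\rL(\Gamma_t)\cong\rL(\Gamma_1)^t$.

Let $t\in\F(\rL(\Gamma_1))$. By Proposition \ref{kurosh}, $\A_1$ has an automorphism $\alpha$ of modulus $t$. It disintegrates into a nonsingular transformation of $[0,1]$ and a field of automorphisms of $\rL(H)^\infty$. The latter preserve the trace, by Theorem \ref{known}(a). So $\alpha(e\otimes1)$ has trace $1$ in almost every fiber, and $t=\Tr(\alpha(e\otimes1))=1$.
\end{proof}

For a countable subgroup $S\leq\Rp$, define
$$G_S=U*\big(*_{s\in S}(H\times\Gamma_s)\big)\quad\text{if }S\neq\{1\},\qquad G_{\{1\}}=H.$$
These groups belong to $\sH$ and are generated by torsion elements.

\begin{thm}\label{countable}
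We have $\F(\rL(G_S))=S$. Moreover, let $X$ be an ICC group with the Haagerup property, and let $\gamma\in\Aut(\rL(X)^\infty)$ have modulus $t$. Then $\gamma$ extends to an automorphism of $\rL(X*G_S)^\infty$ if and only if $t\in S$.
\end{thm}

\begin{proof}
Suppose first that $S\neq\{1\}$. Let $\Nn=\rL(H\times\Gamma_1)$. By Theorems \ref{ampl} and \ref{known}, $\F(\Nn)=\{1\}$ and $\rL(H\times\Gamma_s)\cong\Nn^s$. Hence
$$\A=\bigoplus_{s\in S}\rL(H\times\Gamma_s)^\infty\cong\bigoplus_{s\in S}(\Nn^\infty,s^{-1}\Tr).$$
If $t\in S$, moving the summand $s$ to the summand $s/t$ defines an automorphism $\psi_t$ of $\A$ of modulus $t$. Conversely, suppose that an automorphism of modulus $t$ sends the summand $s$ to the summand $s'$. Since $\F(\Nn)=\{1\}$, we get $t=s/s'\in S$.

Propositions \ref{merge} and \ref{kurosh} now give $\F(\rL(G_S))=S$. Proposition \ref{kurosh} with $\Gamma'=X*U$ gives $\F(\rL(X*G_S))\subset S$. If $t\in S$, apply Proposition \ref{merge} to the automorphism $\gamma\oplus\psi_t$ of $\rL(X)^\infty\oplus\A$. Cutting by the unit of $\rL(X)^\infty$ yields an extension of $\gamma$ to $\rL(X*G_S)^\infty$.

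For $S=\{1\}$, Proposition \ref{kurosh} and Theorem \ref{known}(a) give $\F(\rL(X*H))=\{1\}$. If $t=1$, then up to an inner automorphism $\gamma=\gamma_0\otimes\id$ with $\gamma_0\in\Aut(\rL(X))$, and $\gamma_0$ extends to $\gamma_0*\id$.
\end{proof}

\section{Rigidity for amalgams with a wreath-like product}\label{sec:mark}

We turn to the tool that provides our upper bounds on fundamental groups. Let $B\curvearrowright I$ be an action. A group $C$ belongs to the class $\mathcal{WR}(\ZZ,B\curvearrowright I)$ of \emph{wreath-like products} \cite{CIOS21} if there is a surjection $\varepsilon\colon C\to B$ with kernel $\bigoplus_{i\in I}\ZZ$ such that conjugation by $c\in C$ sends the summand $i$ onto the summand $\varepsilon(c)i$. The following is \cite[Theorem 1.6]{CIOS24}, together with the description of the group given in its proof.

\begin{thm}[\cite{CIOS24}]\label{CIOS}
There is an ICC property (T) group $C\in\mathcal{WR}(\ZZ,B\curvearrowright I)$, where $B$ is a non-elementary ICC hyperbolic group acting on $I$ with finite stabilizers, such that:
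\begin{enumerate}
\item[(a)] a unital $*$-homomorphism $\rL(C)\to\rL(C)^t$ exists only if $t$ is an integer;
\item[(b)] $\F(\rL(C))=\{1\}$, and every unital $*$-endomorphism of $\rL(C)$ is an inner automorphism.
\end{enumerate}
\end{thm}

We fix such a group $C$.

\begin{lem}\label{malnormal}
The group $C$ contains a malnormal free subgroup $F$ of infinite rank.
\end{lem}

\begin{proof}
A non-elementary ICC hyperbolic group has malnormal free subgroups of every finite rank \cite[Theorem 6.14 and Proposition 4.33]{DGO17}. Take a malnormal $E_0\cong\mathbb F_2$ in $B$. Inductively, take a malnormal free subgroup $\langle x_{n+1}\rangle*E_{n+1}$ of rank $3$ in $E_n$, with $E_{n+1}\cong\mathbb F_2$. By normal forms, each of the groups $\langle x_1,\dots,x_n\rangle*E_n$ is malnormal in the preceding one. So the groups $\langle x_1,\dots,x_n\rangle$ are malnormal in $B$, and so is their union.

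Lift this free group isomorphically to $F\leq C$. Suppose that $f\in F\setminus\{1\}$ and $cfc^{-1}\in F$. Then $\varepsilon(c)\in\varepsilon(F)$. After multiplying $c$ by an element of $F$, we may assume that $c\in\ker\varepsilon$, and then $cfc^{-1}=f$. The support of $c$ is thus a finite subset of $I$ invariant under $\varepsilon(f)$. Since $\varepsilon(f)$ has infinite order and stabilizers are finite, the support is empty and $c=1$.
\end{proof}

\begin{thm}\label{mark}
Let $K\in\sH$. Let $K_0\leq K$ be an ICC subgroup with the Haagerup property, and let $K_1,K_2,\dots$ be subgroups of $K$ containing $K_0$. Then there is an ICC group $G$, generated by copies of $K$ and $C$, with the following properties.
\begin{enumerate}
\item[(a)] If $\alpha\in\Aut(\rL(K)^\infty)$ has modulus $t$ and preserves $\rL(K_j)^\infty$ for all $j\geq0$, then $\alpha$ extends to an automorphism of $\rL(G)^\infty$.
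\item[(b)] We have $\rL(C)'\cap\rL(G)=\rL(K_0)$. Every automorphism of $\rL(G)^\infty$ that fixes $\rL(C)$ pointwise preserves $\rL(K_j)^\infty$ for all $j\geq0$.
\item[(c)] For every $\alpha\in\Aut(\rL(G)^\infty)$ there is a unitary $u\in\rL(G)^\infty$ such that $\Ad(u^*)\circ\alpha$ fixes $\rL(C)$ pointwise.
\end{enumerate}
\end{thm}

\begin{proof}
Write the subgroup of Lemma \ref{malnormal} as $F=*_{j\geq1}F_j$ with $F_j\cong\mathbb F_2$. Let $K^+$ be obtained from $K$ by amalgamating $K_j\times F_j$ over $K_j$, for every $j\geq1$. There is a homomorphism $\pi\colon K^+\to K\times F$ that is the identity on $K$ and on each $F_j$. It shows that $K_0$ and the $F_j$ generate a copy of $K_0\times F$ in $K^+$. We define
$$G=K^+*_{K_0\times F}(K_0\times C).$$
Put $\M=\rL(G)$, $\P=\rL(C)$, $\Q=\rL(K_0)$ and $\Nn=\Q\ot\P$.

By Lemma \ref{noT}(b), a property (T) II$_1$ factor has no finite homomorphism into $\rL(K\times\mathbb F_2)^\infty$. Hence it has none into $\rL(K)^\infty$ or $\rL(K_j\times F_j)^\infty$. The proof of that lemma shows that this property passes to amalgams and increasing unions. So there is none into $\rL(K^+)^\infty$, and in particular none into $\rL(K_0\times F)^\infty$. Theorem \ref{IPP}(b) then gives:
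\begin{enumerate}
\item[$(**)$] every intertwiner in $\M^\infty$ of two finite homomorphisms from a property (T) II$_1$ factor to $\Nn^\infty$ lies in $\Nn^\infty$.
\end{enumerate}
In particular, $\P'\cap\M=\Q$, and so $\M$ is a factor.

(a) By Lemma \ref{glue}, $\alpha$ and the automorphisms $\alpha\otimes\id$ of $\rL(K_j)^\infty\ot\rL(F_j)$ extend to $\rL(K^+)^\infty$. The extension equals $\alpha\otimes\id$ on $\Q^\infty\ot\rL(F)$. It can therefore be glued with the automorphism $\alpha\otimes\id$ of $\Q^\infty\ot\P$.

(b) It suffices to show that $\rL(F_j)'\cap\M=\rL(K_j)$ for $j\geq1$. So let $g\in G$ centralize a finite index subgroup $F'\leq F_j$. We must show that $g\in K_j$.

Let $o$ be the vertex of the Bass--Serre tree of $G$ with stabilizer $K^+$. Then $F'$ fixes $o$ and $go$. If $go\neq o$, it fixes the first two edges of the geodesic between them. This gives $k\in K^+$ and $c\in C\setminus F$ with
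$$k^{-1}F'k\subset K_0\times(F\cap cFc^{-1})=K_0.$$
Applying $\pi$ yields a contradiction. Thus $g\in K^+$. In the Bass--Serre tree of $K^+$, the group $F'$ fixes no edge, as one sees again by applying $\pi$. So it fixes only the vertex with stabilizer $K_j\times F_j$. Hence $g\in K_j\times F_j$, and $g\in K_j$ because $F_j$ is ICC.

(c) We begin by locating the property (T) subfactors of $\M$.

\begin{claim}\label{locate}
If $\Tr(p)<\infty$ and $\T\subset p\M^\infty p$ is a II$_1$ factor with property (T), then $\T\prec_\M\P$.
\end{claim}

\begin{proof}[Proof of Claim \ref{locate}]
Since $\T\nprec_\M\rL(K^+)$, Theorem \ref{IPP}(a) gives a finite homomorphism $\varphi\colon\T\to\Nn^\infty$ and a nonzero partial isometry $v$ with $xv=v\varphi(x)$. By $(**)$ we have $v^*v\in\Nn^\infty$, so we may assume that $\varphi(1)=v^*v$. By Lemma \ref{noT}(a), $\varphi(\T)\prec_\Nn\P$. If $w$ is a partial isometry witnessing this, then $vw\neq0$ witnesses $\T\prec_\M\P$.
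\end{proof}

Let $\alpha\in\Aut(\M^\infty)$. By the claim there are a projection $q\in\P^\infty$ of finite trace, a unital $*$-homomorphism $\varphi\colon\P\to q\P^\infty q$, and a nonzero partial isometry $v\in\alpha(e)\M^\infty q$ such that
\begin{equation}\label{inter}
\alpha(x)v=v\varphi(x)\quad\text{for all }x\in\P.
\end{equation}
By Theorem \ref{CIOS}(a), every projection in $\varphi(\P)'\cap q\P^\infty q$ has integer trace. This algebra is therefore finite dimensional. Choose a minimal projection $q_0$ in it with $vq_0\neq0$. Replacing $q$ by $q_0$ and $v$ by the polar part of $vq_0$, we may assume that $\varphi(\P)'\cap q\P^\infty q=\mathbb Cq$. Then $(**)$ gives $\varphi(\P)'\cap q\M^\infty q=\Q q$. Consequently $v^*v=fq$ and $vv^*=\alpha(f'e)$ for some projections $f,f'\in\Q$.

\begin{claim}\label{onto}
$\varphi(\P)=q\P^\infty q$.
\end{claim}

\begin{proof}[Proof of Claim \ref{onto}]
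In this proof we identify $e\M^\infty e$ with $\M$. The map $\Psi=\alpha^{-1}\circ\Ad(v)$ is an isomorphism from $fq\M^\infty fq$ onto $f'\M f'$, and $\Psi(\varphi(x)f)=xf'$ for $x\in\P$. Taking relative commutants, we get $\Psi(f\Q fq)=f'\Q f'$. Hence $\T=\Psi(fq\P^\infty q)$ is a property (T) factor that contains $\P f'$ and commutes with $f'\Q f'$. We have to show that $\T=\P f'$.

By Claim \ref{locate}, there are a finite homomorphism $\psi\colon\T\to\P^\infty$ and a nonzero partial isometry $w$ with $yw=w\psi(y)$ for $y\in\T$. Restricting to $\P f'$ and using $(**)$, we obtain $w\in\Nn^\infty$. The projection $r=ww^*$ commutes with $\P f'$, so $r\in f'\Q f'$. Now $\T r=w\psi(\T)w^*$ is contained in $r\Nn r$ and commutes with $r\Q r$. Thus $\T r\subset\P r$. Since $\T$ is a factor, $y\mapsto yr$ is injective on $\T$, and so $\T=\P f'$.
\end{proof}

By Theorem \ref{CIOS}(b), $\Tr(q)=1$ and $\varphi$ is conjugate in $\P^\infty$ to $x\mapsto xe$. After modifying $v$, equation \eqref{inter} reads $\alpha(x)v=vx$ for $x\in\P$. The projections $vv^*$ and $v^*v$ are nonzero finite projections in the II$_\infty$ factors $\alpha(\Q^\infty)$ and $\Q^\infty$. Choose partial isometries $a_n\in\alpha(\Q^\infty)$ and $b_n\in\Q^\infty$, $n\in\NN$, such that
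$$a_n^*a_n=vv^*,\qquad b_n^*b_n=v^*v,\qquad \sum_na_na_n^*=\sum_nb_nb_n^*=1.$$
Then $u=\sum_na_nvb_n^*$ is a unitary, and $\alpha(x)u=ux$ for all $x\in\P$.
\end{proof}

\section{Extending automorphisms to larger groups}\label{sec:ext}

Theorem \ref{mark} reduces our task to deciding when an automorphism of a group von Neumann algebra extends to that of a larger group. We solve three problems of this kind.

\subsection{Linear conditions}

Let $\X$ and $\Y$ be II$_1$ factors. An identification $\ell^2\otimes\ell^2\cong\ell^2$ gives an injective homomorphism
$$\Out(\X^\infty)\times\Out(\Y^\infty)\to\Out((\X\ot\Y)^\infty),\qquad(\beta',\beta'')\mapsto\beta'\otimes\beta''.$$
It does not depend on the identification, and it is associative. We say that $\beta\in\Aut((\X\ot\Y)^\infty)$ \emph{scales $\X$ by $t$} if, modulo inner automorphisms, $\beta=\beta'\otimes\beta''$ with $\beta'$ of modulus $t$. For $\beta\in\Aut(\X\ot\Y)$ the same words refer to $\beta\otimes\id$. The number $t$ is unique, and it is multiplicative under composition and under tensor products.

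\begin{lem}\label{linear}
Let $X,Y$ be ICC groups, where $X$ has the Haagerup property, and let $S\leq\Rp$ be countable. Suppose that $\beta\in\Aut(\rL(X\times Y)^\infty)$ scales $\rL(X)$ by $t$. Then $\beta$ extends to an automorphism of $\rL((X*G_S)\times Y)^\infty$ if and only if $t\in S$. The same holds with the superscripts $\infty$ removed.
\end{lem}

\begin{proof}
Inner automorphisms always extend, so we may assume that $\beta=\beta'\otimes\beta''$. An extension of $\beta$ preserves $\rL(Y)^\infty$, and hence its relative commutant $\rL(X*G_S)^\infty$. So $\beta$ extends exactly when $\beta'$ extends to $\rL(X*G_S)^\infty$, and Theorem \ref{countable} applies. For the last assertion, an extension of $\beta\otimes\id$ fixes $\mathbb B(\ell^2)$ pointwise, and so it has the form $\widetilde\beta\otimes\id$.
\end{proof}

Let $D=U\times\Alt$. By Theorem \ref{known}(c), every $\beta\in\Aut(\rL(D))$ scales $\rL(U)$ by some number, which we write as $\exp(a(\beta))$. Each copy of $D$ in our construction will carry one real variable $a(\beta)$. We give $\Aut(\rL(D))$ the Polish topology of pointwise convergence in $\|\cdot\|_2$. For an involution $g\in D$, put
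$$\lambda_g(\beta)=\min_{\pm}\|\beta(u_g)\pm u_g\|_2.$$

\begin{lem}\label{shift}
\begin{enumerate}
\item[(a)] The map $a\colon\Aut(\rL(D))\to\RR$ is a continuous, open, surjective homomorphism.
\item[(b)] If $\sum_j\lambda_g(\beta_j)^2<\infty$ for every involution $g\in D$, then $\sum_ja(\beta_j)^2<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Given $t>0$, take $\beta'\in\Aut(\rL(U)^\infty)$ of modulus $t$ and $\beta''\in\Aut(\rL(\Alt)^\infty)$ of modulus $1/t$. Then $\beta'\otimes\beta''$ preserves the trace, so modulo inner automorphisms it has the form $\beta\otimes\id$. Hence $a$ is onto.

The set of quadruples $(\beta,u,\beta',\beta'')$ with $\beta\otimes\id=\Ad(u)\circ(\beta'\otimes\beta'')$ is closed in a Polish space, and the modulus of $\beta'$ is a continuous function on it. So the graph of $a$ is analytic, and $a$ is Borel. A surjective Borel homomorphism between Polish groups is continuous and open, by Pettis' theorem \cite[Section 9]{Ke95}.

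(b) By continuity, $|a(\beta)|\leq1$ whenever $\beta$ is close enough to the identity on finitely many unitaries $u_h$. Since $D$ is perfect and generated by involutions, each such $h$ is a word in involutions in which every letter occurs an even number of times. The signs in the definition of $\lambda_g$ cancel along such a word. Hence there are a finite set $T$ of involutions and $\eta>0$ such that
$$\lambda(\beta):=\max_{g\in T}\lambda_g(\beta)\leq\eta\quad\Longrightarrow\quad|a(\beta)|\leq1.$$
We have $\lambda(\beta^k)\leq k\lambda(\beta)$ and $a(\beta^k)=ka(\beta)$. So $|a(\beta)|\leq1/k$ for every positive integer $k$ with $k\lambda(\beta)\leq\eta$. Therefore $|a(\beta)|\leq2\lambda(\beta)/\eta$ whenever $\lambda(\beta)\leq\eta$. This applies to all but finitely many $\beta_j$.
\end{proof}

\subsection{Square summability}

Let $V$ be a countable set and $D_V=\bigoplus_{j\in V}D_j$, with $D_j=D$. Fix a subset $V'\subset V$. For an involution $g\in D$, let $\sigma$ be the automorphism of $D_V$ that acts by $\Ad(g)$ on $D_j$ for $j\in V'$ and trivially on the other summands. Define $Q_g=D_V\rtimes_\sigma\ZZ/2\ZZ$. The next lemma rests on the classical criterion for an infinite tensor product of inner automorphisms to be inner.

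\begin{lem}\label{square}
Let $\beta_j\in\Aut(\rL(D))$ for $j\in V$, and let $\beta=\bigotimes_j\beta_j\in\Aut(\rL(D_V))$.
\begin{enumerate}
\item[(a)] If $\sum_{j\in V'}\|\beta_j(u_g)-u_g\|_2<\infty$, then $\beta$ extends to a trace preserving automorphism of $\rL(Q_g)$.
\item[(b)] If $\beta$ has such an extension, then $\sum_{j\in V'}\lambda_g(\beta_j)^2<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
For $j\in V'$, let $w_j=\beta_j(u_g)u_g\in\rL(D_j)$. Then $\beta\sigma\beta^{-1}\sigma^{-1}=\Ad(w_j)$ on $\rL(D_j)$, and $w_j\sigma(w_j)=1$.

(a) The product $w=\bigotimes_{j\in V'}w_j$ converges in $\|\cdot\|_2$ to a unitary. It satisfies $\beta\sigma\beta^{-1}=\Ad(w)\sigma$ and $w\sigma(w)=1$. So $u_\sigma\mapsto wu_\sigma$ defines the extension.

(b) The image of $u_\sigma$ is orthogonal to $\rL(D_V)$. It therefore equals $wu_\sigma$ for a unitary $w\in\rL(D_V)$, and $\Ad(w)=\Ad(w_j)$ on $\rL(D_j)$ for $j\in V'$. Choose a finite $V_0\subset V$ with $\|E_{\rL(D_{V_0})}(w)\|_2\geq1/2$.

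Let $J\subset V'\setminus V_0$ be finite. Since $\rL(D_J)$ is a factor, $w=(\bigotimes_{j\in J}w_j)\otimes w'$ for a unitary $w'\in\rL(D_{V\setminus J})$. Hence $\prod_{j\in J}|\tau(w_j)|\geq1/2$. As $J$ is arbitrary, $\sum_{j\in V'}(1-|\tau(w_j)|)<\infty$. Finally, $\tau(w_j)$ is real, so $\lambda_g(\beta_j)^2=2-2|\tau(w_j)|$.
\end{proof}

\subsection{Finite generation}

We use the embedding into a two-generated subgroup of an unrestricted wreath product, due to B.~H.~Neumann, H.~Neumann and P.~Hall \cite{NN59,Ha61}. To make it compatible with automorphisms of the von Neumann algebra, we first subdivide the generators so that each of them is moved very little.

\begin{prop}\label{fg}
Let $K\in\sH$ be generated by torsion elements. Then $K$ is contained in a finitely generated group $\widetilde K\in\sH$ such that every trace preserving automorphism of $\rL(K)$ extends to a trace preserving automorphism of $\rL(\widetilde K)$.
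\end{prop}

\begin{proof}
We enlarge $K$ in three steps, none of which depends on the automorphism $\beta$ to be extended. All extensions are again denoted by $\beta$.

\smallskip\noindent\emph{Step 1: a perfect group.}
Replacing $K$ by $K*U$, we may assume that $K$ is ICC. Let $k_1,k_2,\dots$ be torsion elements that generate $K$. Embed each $\langle k_n\rangle$ in a finite perfect group $P_n$. Let $K'\in\sH$ be obtained from $K$ by amalgamating $P_n$ over $\langle k_n\rangle$ for every $n$. It is generated by the $P_n$, so it is perfect.

The unitaries $u_{k_n}$ and $\beta(u_{k_n})$ have finite order and the same distribution. So $\beta(u_{k_n})=v_nu_{k_n}v_n^*$ for a unitary $v_n$ in the factor $\rL(K)$. By Lemma \ref{glue}, $\Ad(v_n^*)\circ\beta$ can be extended by the identity on $\rL(P_n)$, and hence $\beta$ extends as well. Doing this for each $n$ in turn, we extend $\beta$ to $\rL(K')$.

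\smallskip\noindent\emph{Step 2: almost fixed generators.}
Enumerate $K'=\{h_1,h_2,\dots\}$. Let $K''$ be the free product of $K'$ and the free group on letters $p_{n,k}$, where $n\geq1$ and $0<k<2^n$. Put $p_{n,0}=1$ and $p_{n,2^n}=h_n$. The elements $p_{n,k-1}^{-1}p_{n,k}$, $1\leq k\leq2^n$, generate $K''$. We list them as $s_1,s_2,\dots$.

Write $\beta(u_{h_n})=\exp(iy_n)u_{h_n}$, where $y_n\in\rL(K')$ and $0\leq y_n\leq2\pi$. A maximal abelian subalgebra containing $y_n$ is diffuse, so it contains a projection $q$ with $2\pi\tau(q)=\tau(y_n)$. Subtracting $2\pi q$, we arrange that $\tau(y_n)=0$ and $\|y_n\|\leq2\pi$. Extend $\beta$ to $\rL(K'')$ by
$$\beta(u_{p_{n,k}})=\exp(ik2^{-n}y_n)\,u_{p_{n,k}}.$$
This defines an automorphism, because for $0<k<2^n$ the right hand sides are again free Haar unitaries, free from $\rL(K')$. The formula also holds for $k=0$ and $k=2^n$.

Put $w(g)=\beta(u_g)u_g^*$ for $g\in K''$. If $s=p_{n,k-1}^{-1}p_{n,k}$, then $w(s)$ is conjugate to $\exp(i2^{-n}y_n)$, and so $|1-\tau(w(s))|\leq2\pi^24^{-n}$. There are $2^n$ such elements for each $n$. Therefore
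\begin{equation}\label{summable}
\sum_m|1-\tau(w(s_m))|<\infty.
\end{equation}
Let $N_0=[K'',K'']$, which contains $K'$. We have $w(gh)=w(g)u_gw(h)u_g^*$, and $w(g)\in\rL(K')$ if $g\in K'$ or $g=p_{n,k}$. Hence $w(g)\in\rL(N_0)$ for all $g$. So $\beta$ maps each of the orthogonal subspaces $\rL(N_0)u_g$ into itself, and therefore onto itself. In particular, it preserves $\rL(N_0)$. Also $N_0\in\sH$, because it is an extension of a free product of copies of $K'$ with free quotient.

\smallskip\noindent\emph{Step 3: two generators.}
In the unrestricted wreath product $(K'')^\ZZ\rtimes\ZZ$, let $z$ be the generator of $\ZZ$. Let $f\in(K'')^\ZZ$ take the value $s_m$ at $2^m$ and the value $1$ elsewhere. Put $\widetilde K=\langle f,z\rangle$ and $N=\bigoplus_\ZZ N_0$.

Let $f_m$ be the translate of $f$ that moves the position $2^m$ to $0$. The supports of two distinct translates of $f$ meet in at most one point. So $[f_m,f_n]$ is the element $[s_m,s_n]$ placed at $0$. Conjugating by the $f_l$ and by $z$, we see that $N\leq\widetilde K$. The same observation shows that $\widetilde K/N$ is metabelian, so $\widetilde K\in\sH$. We embed $K\leq N_0$ at the coordinate $0$.

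For $g\in(K'')^\ZZ$ and finite $J\subset\ZZ$, let $w_J(g)=\bigotimes_{j\in J}w(g(j))\in\rL(N)$. Then
$$w_J(gh)=w_J(g)\Ad(g)(w_J(h)).$$
So the elements $g$ for which the net $(w_J(g))_J$ has a limit $W(g)$ in $\|\cdot\|_2$ form a translation invariant subgroup. This subgroup contains $f$ by \eqref{summable}, since for $J\subset J'$,
$$\|w_{J'}(f)-w_J(f)\|_2^2\leq2\sum_{j\notin J}|1-\tau(w(f(j)))|.$$
Hence $\rho(gz^m)=W(g)u_{gz^m}$ is a homomorphism from $\widetilde K$ to the unitary group of $\rL(\widetilde K)$. On $N$ it agrees with the automorphism $\bigotimes_\ZZ\beta$ of $\rL(N)$. For $x\notin N$, the element $\rho(x)\in\rL(N)u_x$ has trace $0$. Thus $\rho$ extends to a trace preserving endomorphism of $\rL(\widetilde K)$. Its range contains $\rL(N)$, and hence every $u_x$. So it is an automorphism, and it extends $\beta$.
\end{proof}

\section{Computations of fundamental groups}\label{sec:comp}

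We can now prove Theorem \ref{main} and Corollary \ref{noflow}.

\begin{proof}[Proof of Theorem \ref{main}]
The implication (c)$\Rightarrow$(b) is trivial, and (b)$\Rightarrow$(a) was explained in the introduction. Assume (a), and let $\Sigma=\log S\leq\RR$. Choose a translation invariant metric $\varrho$ for the Polish topology of $\Sigma$, and put $\|x\|=\varrho(x,0)+|x|$. This is a group norm that defines the same topology. It is complete, because $\Sigma$ is an abelian Polish group.

\smallskip\noindent\emph{A system of conditions describing $\Sigma$.}
Let $(s_m)_{m\in\NN}$ be a dense sequence in $(\Sigma,\|\cdot\|)$, and put $r_m=\|s_m\|^{1/2}$. Let $\Delta\leq\RR$ be the countable group generated by all the $s_m$ and $r_m$. Choose real numbers $\omega_m$ that are linearly independent over $\mathbb Q$ modulo $\mathbb Q\Delta$. For a finitely supported sequence $k\in\ZZ^{(\NN)}$, write $\omega(k)=\sum_mk_m\omega_m$ and $s(k)=\sum_mk_ms_m$.

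Let $V$ be a countable set indexing real variables $b_n$, $c_{n,m}$ and $d_n$, where $n,m\geq0$. Let $V'\subset V$ index the variables $c_{n,m}$ and $d_n$. Consider the following conditions for all $n$ and $m$, where $k$ ranges over $\ZZ^{(\NN)}$:
\begin{equation}\label{system}
\begin{gathered}
b_n\in\{\omega(k)\},\qquad c_{n,m}\in\Delta,\qquad d_n+d_{n+1}\in\Delta,\\
b_n+c_{n,m}\in\{\omega(k)+k_mr_m\},\qquad b_n+d_n+d_{n+1}\in\{\omega(k)+s(k)\}.
\end{gathered}
\end{equation}
Each condition requires the sum of the variables in a finite set $J\subset V$ to lie in a countable subgroup $\Lambda\leq\RR$. Let $\mathcal L$ be the set of these pairs $(J,\Lambda)$. Since $\omega(k)\in\Delta$ only for $k=0$, the system \eqref{system} holds if and only if there are $k^{(n)}\in\ZZ^{(\NN)}$ such that
\begin{equation}\label{solution}
b_n=\omega(k^{(n)}),\qquad c_{n,m}=k^{(n)}_mr_m,\qquad d_n+d_{n+1}=s(k^{(n)}).
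\end{equation}

\begin{claim}\label{series}
If \eqref{solution} holds and the variables in $V'$ are square summable, then
$$d_0=\sum_{n\geq0}(-1)^ns(k^{(n)})\in\Sigma.$$
\end{claim}

\begin{proof}[Proof of Claim \ref{series}]
Since $|l|\leq l^2$ for integers $l$,
$$\sum_n\|s(k^{(n)})\|\leq\sum_{n,m}|k_m^{(n)}|\,r_m^2\leq\sum_{n,m}c_{n,m}^2<\infty.$$
So the series converges in $\Sigma$, and it converges to the same limit in $\RR$. Its partial sums are $d_0\pm d_n$, and $d_n\to0$.
\end{proof}

\noindent\emph{The group.}
Write $D_j=U_j\times\Alt_j$ for $j\in V$. For finite $J\subset V$, write $D_V=U_J\times Y_J$, where $U_J=\bigoplus_{j\in J}U_j$ and $Y_J$ is the sum of all the other factors. For $(J,\Lambda)\in\mathcal L$, let
$$P_{J,\Lambda}=(U_J*G_{\exp\Lambda})\times Y_J.$$
For each involution $g\in D$, let $Q_g$ be the group associated with $V'\subset V$ in Lemma \ref{square}. Let $K_*$ be the free product of all the groups $P_{J,\Lambda}$ and $Q_g$, amalgamated over $D_V$. It belongs to $\sH$ and is generated by torsion elements. Let $\widetilde K\geq K_*$ be given by Proposition \ref{fg}.

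Let $o\in V$ be the index of the variable $d_0$. Let $K_0=(\ZZ/2\ZZ)\wr\ZZ$, a finitely generated amenable ICC group. Define
$$P=((K_0\times U_o)*H)\times\Alt_o,\qquad K=(K_0\times\widetilde K)*_{K_0\times D_o}P.$$
Then $K\in\sH$, and $K$ is generated by the finitely generated groups $K_0$, $\widetilde K$ and $H$. Apply Theorem \ref{mark} to $K$, to $K_0$, and to the countable family of subgroups
\begin{equation}\label{family}
P,\qquad K_0\times D_j,\qquad K_0\times P_{J,\Lambda},\qquad K_0\times Q_g.
\end{equation}
We obtain an ICC group $G$. It is finitely generated, because $C$ has property (T). We show that $\F(\rL(G))=S$.

\smallskip\noindent\emph{The inclusion $\F(\rL(G))\subset S$.}
Let $\alpha\in\Aut(\rL(G)^\infty)$ have modulus $t$. By Theorem \ref{mark}, we may assume that $\alpha$ fixes $\rL(C)$ pointwise. It then preserves $\rL(K_0)^\infty$, and it preserves $\rL(X)^\infty$ for every subgroup $X$ in \eqref{family}. Let $\gamma$ be its restriction to $\rL(K_0)^\infty$, which has modulus $t$. Taking relative commutants of $\rL(K_0)^\infty$, we see that $\alpha$ restricts to trace preserving automorphisms of $\rL(D_j)$, $\rL(P_{J,\Lambda})$ and $\rL(Q_g)$.

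Let $\beta_j$ be the restriction of $\alpha$ to $\rL(D_j)$, and give the variable with index $j$ the value $a(\beta_j)$. The automorphism $\bigotimes_j\beta_j$ scales $\rL(U_J)$ by $\exp(\sum_{j\in J}a(\beta_j))$. By Lemma \ref{linear}, the system \eqref{system} holds. By Lemmas \ref{square}(b) and \ref{shift}(b), the variables in $V'$ are square summable. Claim \ref{series} gives $d_0\in\Sigma$.

Finally, $\gamma\otimes\beta_o$ scales $\rL(K_0\times U_o)$ by $t\exp(d_0)$, and it extends to $\rL(P)^\infty$. Since $H=G_{\{1\}}$, Lemma \ref{linear} gives $t=\exp(-d_0)\in S$.

\smallskip\noindent\emph{The inclusion $S\subset\F(\rL(G))$.}
Enumerate the involutions of $D$ as $g_1,g_2,\dots$, and for $n\geq1$ put
$$\mathcal O_n=\{\beta\in\Aut(\rL(D))\mid\|\beta(u_{g_l})-u_{g_l}\|_2<2^{-n}\text{ for all }l\leq n\}.$$
By Lemma \ref{shift}(a), there are numbers $1\geq\delta_1\geq\delta_2\geq\dots>0$ with $[-\delta_n,\delta_n]\subset a(\mathcal O_n)$.

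Let $t\in S$ and $d_0=-\log t\in\Sigma$. By density, choose $m_0,m_1,\dots$ inductively so that $d_{n+1}=s_{m_n}-d_n$ satisfies $\|d_{n+1}\|\leq\delta_{n+1}^2/2$. Let $k^{(n)}$ be the basis vector at $m_n$, and define $b_n$ and $c_{n,m}$ by \eqref{solution}. Then $c_{n,m}=0$ for $m\neq m_n$. For $n\geq1$,
$$|d_n|\leq\delta_n,\qquad c_{n,m_n}^2=\|d_n+d_{n+1}\|\leq\delta_n^2.$$
For each $j\in V$, choose $\beta_j\in\Aut(\rL(D))$ such that $a(\beta_j)$ is the value of the variable with index $j$. We take $\beta_j=\id$ when this value is $0$, and $\beta_j\in\mathcal O_n$ when the variable is $d_n$ or $c_{n,m_n}$ with $n\geq1$. Then $\sum_{j\in V'}\|\beta_j(u_g)-u_g\|_2<\infty$ for every involution $g\in D$.

By Lemmas \ref{linear} and \ref{square}(a), $\bigotimes_j\beta_j$ extends to every $\rL(P_{J,\Lambda})$ and every $\rL(Q_g)$. By Lemma \ref{glue} it extends to $\rL(K_*)$, and by Proposition \ref{fg} to a trace preserving automorphism $\widetilde\beta$ of $\rL(\widetilde K)$.

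The factor $\rL(K_0)$ is hyperfinite, so there is $\gamma\in\Aut(\rL(K_0)^\infty)$ of modulus $t$. Since $t\exp(d_0)=1$, Lemma \ref{linear} extends $\gamma\otimes\beta_o$ to $\rL(P)^\infty$. Gluing this extension with $\gamma\otimes\widetilde\beta$ gives an automorphism of $\rL(K)^\infty$ of modulus $t$. It preserves $\rL(K_0)^\infty$ and the algebras of all the subgroups in \eqref{family}. By Theorem \ref{mark}(a), $t\in\F(\rL(G))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{noflow}]
Let $G$ be the group constructed above for $S=\Rp$. To each $\alpha\in\Aut(\rL(G)^\infty)$ we associated automorphisms $\beta_j$, after an inner perturbation that makes $\alpha$ fix $\rL(C)$ pointwise. By Theorem \ref{mark}(b), two such perturbations differ by a unitary of $\rL(K_0)^\infty$, and this unitary commutes with every $\rL(D_j)$. So the maps $\alpha\mapsto\beta_j$ are well defined homomorphisms. The same is then true of the maps $\alpha\mapsto k^{(n)}\in\ZZ^{(\NN)}$ determined by \eqref{solution}.

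Let $(\alpha_r)_{r\in\Rp}$ be any action on $\rL(G)^\infty$. A homomorphism from a divisible group to a free abelian group is trivial, so $k^{(n)}(\alpha_r)=0$ for all $n$ and $r$. By Claim \ref{series}, the corresponding $d_0$ is $0$. Hence every $\alpha_r$ has modulus $\exp(-d_0)=1$.
\end{proof}

\end{document}
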